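\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\HH{\mathbb{H}}
\def\bP{\mathbf{P}}
\def\bE{\mathbf{E}}
\def\X{\mathcal{X}}
\def\M{\mathcal{M}}
\def\F{\mathcal{F}}
\def\fm{\mathfrak{m}}
\def\fe{\mathfrak{e}}
\def\al{\alpha}
\def\ep{\epsilon}
\def\la{\lambda}
\def\si{\sigma}
\def\om{\omega}
\def\Om{\Omega}
\def\de{\delta}
\def\ga{\gamma}
\def\ka{\kappa}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Random Traveling Waves in the Plane]{Existence, Stability, Uniqueness and Recurrence of Random Traveling Waves in Planar Media of Ignition Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

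\begin{abstract}
This paper treats reaction-diffusion equations in the plane with a stationary ergodic reaction of ignition type. No mixing or smallness is assumed. Random traveling waves in the sense of Matano and Shen are shown to exist in every direction that is normal to the spreading shape at a regular point, and hence in every direction when the medium is isotropic in law. In any direction in which such a wave exists, it is unique, and the profiles of front-like solutions converge to it in probability. Solutions with compactly supported data converge to these waves at most points. Finally, every ergodic stationary family of waves is shown to be a function of the medium, so that it inherits the recurrence of the medium. The main tool is a two-dimensional substitute for the zero number argument.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We study the equation
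\begin{equation}\label{main}
u_t=\Delta u+f(x,u),\quad x\in\R^2,
\end{equation}
where $f$ is a random reaction of ignition type. When $f$ does not depend on $x$, propagation is described by traveling waves, a theory that goes back to Kanel (see \cite{Ka62}). In periodic media their role is taken by the pulsating fronts of Xin and of Berestycki and Hamel (see \cite{Xin92,BeHa02}), which exist in all directions and all dimensions. Their appearance in the Cauchy problem is studied in \cite{GHR}.

For media without periodicity, Matano and Shen (see \cite{Ma03,Sh04}) proposed to look for entire solutions whose profile is a function of the medium seen from the interface. Nolen and Ryzhik (see \cite{NoRy09}) constructed such random traveling waves for ignition reactions on the line. Existence, stability and uniqueness of waves in general heterogeneous media were obtained in \cite{NoRy09,MRS10,MNRR09} on the line and in \cite{Zl13} in cylinders. For time heterogeneous media on the line, W. Shen and Z. Shen (see \cite{ShSh}) proved that the wave is stable, unique, and as recurrent as the medium. In all these works the interface is bounded, so a single number locates it.

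With two unbounded directions, much less is known. Zlato\v{s} (see \cite{Zl17}) proved that typical solutions have bounded width in dimensions at most three. He also gave planar media without transition fronts, and showed that a solution trapped between two time shifts of an entire solution need not approach time shifts of it. So no analogue of the one-dimensional theory holds in every planar medium. In stationary ergodic media, Lin and Zlato\v{s} (see \cite{LiZl19}) found a deterministic spreading shape and proved homogenization in the isotropic case. Zhang and Zlato\v{s} (see \cite{ZhZl22}) proved homogenization under finite range of dependence. These results locate the front to leading order and do not describe its profile. As noted in \cite[Section 1.1]{LiZl19}, it has been unclear whether analogues of pulsating fronts exist in such media.

The aim of this paper is to construct these waves in the plane and to prove their stability, uniqueness and recurrence. Write $f\cdot y=f(\cdot+y,\cdot)$. Fix $L\ge1$ and $0<\theta_0\le\theta_1<\theta_*<1$, and assume the following.
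\begin{itemize}
\item[\rm(H1)] {\it $\Om$ is a translation invariant set of $L$-Lipschitz functions $f:\R^2\times[0,1]\to[0,\infty)$, compact for locally uniform convergence, and $\PP$ is a translation invariant ergodic probability measure on $\Om$.}
\item[\rm(H2)] {\it For each $f\in\Om$ and $x\in\R^2$ there is $\theta\in[\theta_0,\theta_1]$ such that $f(x,u)>0$ exactly when $\theta<u<1$.}
\item[\rm(H3)] {\it Each $f(x,\cdot)$ is nonincreasing and $C^1$ on $[\theta_*,1]$, and $f_u(x,u)\to f_u(x,1)$ as $u\to1$, uniformly in $x$ and $f$.}
\end{itemize}
The standard example is $f(x,u)=q(x)f_0(u)$, where $f_0$ is an ignition reaction and $q$ is a uniformly Lipschitz stationary ergodic field lying between two positive constants.

For a solution $u$, define the \emph{arrival time} at $x$ and the \emph{profile} at $x$ by
\[
T_u(x)=\inf\{t\,|\,u(t,x)\ge\theta_*\},\qquad \Pi_xu=u(T_u(x)+\cdot,x+\cdot).
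\]

\begin{defn}\label{def-wave}
(i) An entire solution $0<U<1$ of \eqref{main} is a \emph{generalized traveling wave}, or briefly a \emph{wave}, if there is $T:\R^2\to\R$ such that
\[
\lim_{t\to-\infty}U(T(x)+t,x)=0,\quad \lim_{t\to\infty}U(T(x)+t,x)=1\quad\text{uniformly in }x\in\R^2.
\]
(ii) A \emph{random traveling wave} is a measurable map $f\mapsto U^f$, defined on an invariant set of full measure, such that $U^f$ is a wave for $f$ and
\[
\Pi_yU^f=U^{f\cdot y}\quad\text{for all }y\in\R^2.
\]
\end{defn}

Part (i) is a bounded width condition in the spirit of \cite{Zl17}. It does not restrict the geometry of the interface, which in a random medium may enclose large unburnt pockets. Part (ii) is the definition of \cite{Sh04,NoRy09}, written in terms of arrival times. It includes the normalization $T_{U^f}(0)=0$. We will see that every random traveling wave has a deterministic \emph{direction} $e\in\mathbb S^1$ and \emph{speed} $c\in(0,\infty)$, in the sense that $T_{U^f}(x)=x\cdot e/c+o(|x|)$ almost surely.

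Let $u$ solve \eqref{main} with measurable initial data $0\le u_0\le1$. We call $u$ \emph{front-like in direction $e$} if $u_0$ is deterministic, depends only on $x\cdot e$, decays exponentially as $x\cdot e\to\infty$, and satisfies $\liminf_{x\cdot e\to-\infty}u_0>\theta_1$. We call $u$ \emph{spark-like} if $u_0$ has compact support and $u\to1$ locally uniformly as $t\to\infty$. Almost surely, spark-like solutions invade approximately the set $t\mathcal S$ by time $t$, where the \emph{spreading shape} $\mathcal S$ is a deterministic convex body (see \cite{LiZl19} and Section \ref{sec-existence}). A point of $\partial\mathcal S$ is \emph{regular} if it has only one outer unit normal. All but countably many boundary points are regular.

Our first result concerns existence.

\begin{thm}\label{thm-existence}
Assume {\rm(H1)--(H3)}. Let $e$ belong to the closure of the set of outer unit normals at regular points of $\partial\mathcal S$. Then there is a random traveling wave with direction $e$ and speed $\max_{x\in\mathcal S}x\cdot e$. In particular, if $\PP$ is invariant under rotations, there is a random traveling wave in every direction.
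\end{thm}

The second result concerns stability. Its first part applies to any direction. For a compact set $Q\subset\R\times\R^2$, let $\|\cdot\|_Q$ be the supremum norm on $Q$.

\begin{thm}\label{thm-stability}
Assume {\rm(H1)--(H3)}. Let $U^f$ be a random traveling wave with direction $e$.
\begin{itemize}
\item[\rm(i)] If $u$ is front-like in direction $e$, then for every $Q$,
\[
\|\Pi_xu-\Pi_xU^f\|_Q\to0\quad\text{in probability as }x\cdot e\to\infty.
\]
\item[\rm(ii)] If $e$ is the normal at a regular point $\xi\in\partial\mathcal S$, then almost surely, for every spark-like $u$ and every $Q$,
\[
\lim_{r\to0}\limsup_{R\to\infty}\frac1{|B_{rR}|}\int_{B_{rR}(R\xi)}\|\Pi_xu-\Pi_xU^f\|_Q\,dx=0.
\]
\end{itemize}
\end{thm}

Thus, near $x$, the solution is close to a time shift of the wave, and the shift may depend on $x$. Stability leads to uniqueness.

\begin{thm}\label{thm-uniqueness}
Assume {\rm(H1)--(H3)}. Two random traveling waves with the same direction coincide almost surely.
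\end{thm}

For recurrence, let $\X$ be the set of pairs $(f,U)$, where $f\in\Om$ and $U$ is a wave for $f$ with $T_U(0)=0$. The group $\R^2$ acts on $\X$ by $(f,U)\mapsto(f\cdot y,\Pi_yU)$. A \emph{wave measure} is an ergodic invariant probability measure on $\X$ with first marginal $\PP$. In principle, the wave could carry randomness beyond that of the medium. This does not happen.

\begin{thm}\label{thm-recurrence}
Assume {\rm(H1)--(H3)}. Every wave measure is the law of $(f,U^f)$ for some random traveling wave. If $\Om$ is the hull of an almost periodic reaction, then almost surely $x\mapsto\Pi_xU^f(t,y)$ and $x\mapsto\nabla T_{U^f}(x)$ are Besicovitch almost periodic, with frequencies in the frequency module of the reaction.
\end{thm}

We do not decide existence for directions interior to the normal cone at a corner of $\mathcal S$, and we obtain no rate of convergence.

Related stationary objects are known for Burgers equations (see \cite{BCK14,DGR21}), first-passage percolation (see \cite{LiNe96,DaHa14}) and directed polymers (see \cite{JRS26}). Those theories use geodesics, linear polymer formulas or $L^1$ contraction, none of which is available for \eqref{main}. Our existence proof selects a slope by the extreme point argument of Damron and Hanson \cite{DaHa14} and of Cardaliaguet and Souganidis \cite{CaSo17}. That argument produces only a wave measure. The main work is to show that the medium determines the wave.

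To do this, we show that the time lag between two waves is a submartingale for one random walk running backward in time, and a supermartingale for another. If the lag oscillates, we start walks at its high and low points. If these could not cross, a planar counting argument, related to that of Licea and Newman \cite{LiNe96}, would give a contradiction. They can cross, because heat travels through the tails of the front. The key estimate bounds the probability of a crossing by a quantity that is summable along each walk. It is proved by switching paths at the crossing, an idea that goes back to Karlin and McGregor \cite{KaMc59}. Here the two paths reach the crossing at different times, and we exploit the fact that waiting in the unburnt region costs almost nothing.

Section \ref{sec-basic} contains uniform estimates for waves. Section \ref{sec-walk} constructs the walks and proves the crossing estimate. Section \ref{sec-count} contains the counting argument and a Liouville theorem. Theorem \ref{thm-stability}(i) is proved in Section \ref{sec-stability}, Theorems \ref{thm-uniqueness} and \ref{thm-recurrence} in Section \ref{sec-unique}, and Theorems \ref{thm-existence} and \ref{thm-stability}(ii) in Section \ref{sec-existence}.

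\section{Uniform Estimates for Generalized Traveling Waves}\label{sec-basic}

From now on we assume (H1)--(H3), set $f=0$ for $u\notin[0,1]$, and write $U^s=U(\cdot+s,\cdot)$ for $s\in\R$. The results of this section are versions of known ones (see \cite{Zl17}), and we include short proofs. The first uses the sliding method of \cite{BeNi91}.

\begin{lem}\label{lem-mono}
Every wave satisfies $U_t>0$.
\end{lem}
\begin{proof}
Choose $M$ such that $U\le\theta_0$ for $t\le T(x)-M$ and $U\ge\theta_*$ for $t\ge T(x)+M$. Let $\Sigma=\{|t-T(x)|\le M\}$. Any limit of translates $U(\cdot+t_n,\cdot+x_n)$ with $t_n-T(x_n)$ bounded is an entire solution for a medium in $\Om$, and at $x=0$ it tends to $0$ and $1$ as $t\to-\infty$ and $t\to\infty$.

Suppose that $s>0$ and $U\le U^s$ on $\Sigma$. Where $U>U^s$, both values are at most $\theta_0$ or both are at least $\theta_*$. So $(U-U^s)^+$ is a subsolution of the heat equation. If its supremum were positive, it would be attained in a limit as above, and then at all earlier times by the strong maximum principle. This contradicts the behavior as $t\to-\infty$. Hence $U\le U^s$ everywhere.

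The strong maximum principle for limits also gives $\sup_\Sigma U<1$, so $U\le U^s$ for large $s$. Let $s_*\ge0$ be minimal such that this holds for all $s\ge s_*$. If $s_*>0$, then $\inf_\Sigma(U^{s_*}-U)>0$, since otherwise some limit would be periodic in time. As $U_t$ is bounded, we could then decrease $s_*$. Thus $U_t\ge0$, and the strong maximum principle gives $U_t>0$.
\end{proof}

The function $f_{\inf}(u)=\min_{f\in\Om}f(0,u)$ is positive on $(\theta_1,1)$. Fix a continuous, radial, compactly supported $\varphi\ge0$ with
\[
\Delta\varphi+f_{\inf}(\varphi)\ge0,\qquad \theta_*<\varphi(0)=\max\varphi<1 .
\]
One obtains it by extending by zero an energy minimizer for the Dirichlet problem in a large disc (see \cite{BeLi80}). If $E$ is a point or a closed half-plane, let $v^E$ solve \eqref{main} with initial data $\sup_{y\in E}\varphi(\cdot-y)$. It is increasing in $t$. Since $v^E(t)\le e^{Lt}e^{t\Delta}v^E(0)$, we have $T_{v^E}(x)\ge c\dist(x,E)-C$.

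\begin{lem}\label{lem-width}
There are $C_0,\mu>0$ such that, for every $f\in\Om$, every wave $v$ and every $v=v^E$ satisfy:
\begin{itemize}
\item[\rm(i)] $|T_v(x)-T_v(y)|\le C_0(1+|x-y|)$;
\item[\rm(ii)] $v(T_v(x)+t,x)\to1$ as $t\to\infty$, uniformly in $x$, $v$ and $f$;
\item[\rm(iii)] $v(t,x)\le C_0e^{\mu(t-T_v(x))}$.
\end{itemize}
\end{lem}
\begin{proof}
We claim that for each $\zeta>0$ there is $\tau$ such that
\begin{equation}\label{ignite}
v(t,x)\ge\theta_*\ \text{ or }\ f(x,v(t,x))\ge\zeta\quad\Longrightarrow\quad v(t+\tau,\cdot)\ge1-\zeta\ \text{ on }B_1(x).
\end{equation}
Otherwise compactness gives $f\in\Om$ and a nondecreasing solution which exceeds the ignition temperature at the origin and stays at most $1-\zeta$ at some point. Its limit as $t\to\infty$ is bounded and superharmonic in $\R^2$, hence constant. This contradicts (H2). Statements (i) and (ii) follow from \eqref{ignite}.

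Mollify $T_v$ at a large fixed scale to get $\tilde T$ with $|\tilde T-T_v|+|\nabla\tilde T|\le C$ and $|\Delta\tilde T|\le\frac14$. For small $\mu$, the function $\Psi=e^{\mu(t-\tilde T)}$ satisfies $\Psi_t-\Delta\Psi\ge\frac\mu2\Psi$. Let $0<\de\le\theta_0/2$. By \eqref{ignite} with $\zeta=\min\{\mu\theta_0/8,1-\theta_*\}$, we have $f(x,v)\le\frac\mu4(v-\de)^+$ for $t<T_v(x)-\tau$. In this region $\psi=(v-\de)^+/\Psi$ satisfies
\[
\psi_t-\Delta\psi+2\mu\nabla\tilde T\cdot\nabla\psi\le-\tfrac\mu4\psi .
\]
Elsewhere $\psi\le C$. For a wave, $\psi$ is bounded. For $v^E$, it is bounded on bounded time intervals and is at most $C$ at $t=0$. The maximum principle gives $\psi\le C$, and we let $\de\to0$.
\end{proof}

It follows that $\X$ is compact for locally uniform convergence and that the action is continuous. Also, the pairs $(f\cdot x,\Pi_xv^E)$ approach $\X$ as $\dist(x,E)\to\infty$, uniformly in $f$ and together with first derivatives. Define $T_v(x,\la)$ by $v(T_v(x,\la),x)=\la$. By compactness and Lemma \ref{lem-mono}, for each compact interval $J\subset(0,1)$ there is $C_J$ such that
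\begin{equation}\label{steep}
\begin{gathered}
C_J^{-1}\le v_t\le C_J\ \text{ where }v\in J,\\
T_v(x,\la)\text{ is $C_J$-Lipschitz in $(x,\la)$ for }\la\in J.
\end{gathered}
\end{equation}
This holds everywhere for waves, and in $\{\dist(x,E)\ge C_J\}$ for $v^E$. We enlarge $L$ so that $L\ge C_{\{\theta_*\}}$.

For a wave measure $\fm$, put $p=\int\nabla T_U(0)\,d\fm$ and call it the \emph{slope} of $\fm$. The field $\nabla T_U$ is bounded, stationary and ergodic, so the ergodic theorem gives
\begin{equation}\label{slope}
T_U(x)=p\cdot x+o(|x|)\quad\fm\text{-almost surely}.
\end{equation}

Other initial data are handled by a supersolution of Fife--McLeod type (see \cite{FiMc77}).

\begin{lem}\label{lem-data}
Let $u$ be front-like and $E=\{x\cdot e\le0\}$, or let $u$ be spark-like and $E=\{0\}$. Then $|T_u-T_{v^E}|\le C$. If $\dist(x_n,E)\to\infty$, then along a subsequence $(f\cdot x_n,\Pi_{x_n}u)$ converges to some $(\tilde f,W)\in\X$, and $T_u(x_n+\cdot)-T_u(x_n)\to T_W$. In the front-like case $C$ is independent of $f$, and $f$ may depend on $n$.
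\end{lem}
\begin{proof}
Write $v=v^E$. There is $t_0$ with $u(t_0)\ge v(0)$. In the front-like case this follows, uniformly in $f$, from comparison with $f_{\inf}$ and Lemma \ref{lem-width}.

For small $\mu'>0$ and large $r$, the function
\[
q=\tfrac{\theta_0}2\min\big\{1,e^{-\mu'(\dist(x,E)-r-\mu't)}\big\}
\]
is a supersolution of the heat equation, and $u_0\le v(\zeta_0)+q(0)$ for large $\zeta_0$. Let $\zeta(t)=\zeta_0+C'(1-e^{-ct})$. Where $v(t+\zeta,x)\in[\theta_0/2,\theta_*]$, we have $\dist(x,E)\ge(t+\zeta_0)/C_0-1$, so $q\le Ce^{-ct}$ and $v_t\ge c$. Elsewhere $f(x,v+q)\le f(x,v)$. Thus $v(t+\zeta(t),x)+q$ is a supersolution for large $C'$, and
\[
v(t-t_0,x)\le u(t,x)\le v(t+\zeta_0+C',x)+q(t,x)
\]
(the first inequality for $t\ge t_0$). For each fixed $M$, $q\to0$ on $\{t\le T_v(x)+M\}$ as $\dist(x,E)\to\infty$. So $|T_u-T_v|\le C$, and each limit $W$ lies between two time shifts of a wave. Hence $W$ is a wave. The arrival times converge because $W_t>0$.
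\end{proof}

\section{Random Walks Associated with the Time Lag}\label{sec-walk}

In this section the medium $f$ is fixed, and until Subsection \ref{sub-half}, $U$ and $V$ are two waves. Fix $\ga\in(0,1]$. A number $\ep\in(0,1]$, depending only on $L$, will be chosen in Lemma \ref{lem-cross}. The distinction between two kinds of constants matters: $K,K_1,\dots$ depend only on $L$, while $C$ and $c$ may also depend on $\Om$, $\ep$ and $\ga$.

Choose $0<\eta<\min\{\theta_0,1-\theta_*\}$ with $|f_u(x,u)-f_u(x,1)|\le\ep$ for $u\ge1-\eta$. Set $J=[\eta,1-\eta]$ and define the \emph{time lag}
\[
H(x,\la)=T_V(x,\la)-T_U(x,\la)\quad(\la\in J),\qquad h(x)=T_V(x)-T_U(x).
\]
By \eqref{steep}, $H$ is $C$-Lipschitz.

\subsection{Kernel Estimates}

For $X=(t,x)$ write $X-\ell=(t-\ell,x)$. If $Y=(t-\tau,y)$ with $\tau>0$, we say that $Y$ precedes $X$ by $\tau$, and we set
\[
D(X,Y)=\tau+|x-y|^2/\tau\ge2|x-y|.
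\]
For measurable $k$ with $|k|\le L+1$, let $G_k(X,Y)$ be the fundamental solution of $\partial_t-\Delta+k$. By the Feynman--Kac formula, $G_k/G_0$ is the expectation of $\exp(-\int k)$ along the Brownian bridge from $Y$ to $X$.

\begin{lem}\label{lem-kernel}
{\rm(i)} Let $X,Z,Z',Y$ be in decreasing order of time, with gaps at least $1,2,1$. Then
\begin{align*}
G_k(X,Z')&\ge e^{-KD(Z,Z')}G_k(X,Z),\\
G_k(X,Y)&\ge e^{-KD(Z,Z')}G_k(X,Z)G_k(Z',Y).
\end{align*}
{\rm(ii)} Let $X_0=(t_0,x_0)$, and suppose that $k=0$ on $\{t\le t_0-L|x-x_0|-C\}$. If $Y$ precedes $X_0$ by at least $1$ and $\ell\ge1$, then
\[
G_k(X_0,Y-\ell)\ge ce^{-\ep\ell}G_k(X_0-\ell,Y-\ell).
\]
\end{lem}
\begin{proof}
The parabolic Harnack inequality (see \cite{ArSe67}) states that a positive solution of $\psi_t-\Delta\psi+k\psi=0$ satisfies $\psi(X)\ge e^{-KD(X,Z)}\psi(Z)$, provided $Z$ precedes $X$ by at least $1$ and $\psi$ is defined during the unit of time before $Z$. Its adjoint version is the first inequality in (i). For the second, use the semigroup identity at the time halfway between $Z$ and $Z'$, integrate over a unit disc about the midpoint, and apply both versions.

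For (ii), let $B$ be the disc about $x_0$ with principal Dirichlet eigenvalue $\ep$. Then $k=0$ on $(-\infty,t_0-C]\times B$. Apply the Harnack inequality to $G_k(\cdot,Y-\ell)$ during the unit of time after $t_0-\ell$ and during $[t_0-C,t_0]$. In between, compare with a multiple of $e^{-\ep t}$ times the eigenfunction. For bounded $\ell$ the Harnack inequality alone suffices.
\end{proof}

Define
\[
\bar k(t,x)=-f_u(x,1)\mathbf 1_{\{U(t,x)>1-\eta\}}\in[0,L],\qquad \bar G=G_{\bar k}\le G_0 .
\]
Since $\bar k$ is nondecreasing in $t$,
\begin{equation}\label{shift}
\bar G(X-\ell,Y-\ell)\ge\bar G(X,Y),\quad\ell\ge0.
\end{equation}

\subsection{A Mean Value Property}

For $s\in\R$, the difference $w=U-V^s$ solves $w_t=\Delta w+gw$. Here $g$ is the difference quotient of $f$; where $w=0$, we take $g=f_u(x,U)$ if $U>1-\eta$, and $g=0$ otherwise. Let
\[
\M=\{\max(U,V^s)\ge\eta,\ \min(U,V^s)\le1-\eta\},\qquad \F=\{U\in J\}\cup\{V^s\in J\}\subset\M .
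\]
Put $k=-g$ off $\M$, $k=L+1$ on $\F$, and $k=\bar k$ on $\M\setminus\F$. Then $k\ge0$ and $g+k\ge0$, with $g+k=0$ off $\M$ and $g+k\ge1$ on $\F$. Moreover,
\begin{equation}\label{k-bounds}
\bar k-\ep\le k\le\bar k+\ep+(L+1)\mathbf 1_\F,\qquad |\{t\,|\,(t,x)\in\F\}|\le C .
\end{equation}
Given $X_0=(t_0,x_0)$ and a delay $\tau\ge1$, we redefine $k=-g$ for $t>t_0-\tau$. Then $G_k\le e^{L\tau}G_0$, and Duhamel's formula gives
\begin{equation}\label{duhamel}
w(X_0)=\int_{\M\cap\{t\le t_0-\tau\}}G_k(X_0,Y)\,(g+k)w\,dY .
\end{equation}
There is no contribution from $t=-\infty$, by Lemma \ref{lem-width}(iii).

For $Y=(t,y)\in\M$, the number $\la(Y)=\min\{\max(U,V^s)(Y),1-\eta\}$ belongs to $J$ and lies between $U(Y)$ and $V^s(Y)$. Set
\[
\de(Y)=H(y,\la(Y))-s .
\]
The time $t$ lies between $T_U(y,\la(Y))$ and $T_V(y,\la(Y))-s$, whose difference is $\de(Y)$. So $w$ and $\de$ have the same sign. By \eqref{steep} on a slightly larger interval and the boundedness of $U_t$ and $V_t$,
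\begin{equation}\label{ratio}
c/(1+|\de|)\le w/\de\le C\quad\text{on }\M,
\end{equation}
with the convention $0/0=1$.

Now suppose that $t_0=T_U(x_0,\la_0)$ and $|s-H(x_0,\la_0)|\le1$ for some $\la_0\in J$. Then $U,V^s<\eta$ on $\{t\le t_0-L|x-x_0|-C\}$, so Lemma \ref{lem-kernel}(ii) applies to $k$ and to $\bar k$. On $\M$ we have $t_0-t\le L|y-x_0|+C$. Therefore, with $\mu_0=1/(12L^2)$,
\begin{equation}\label{tail}
G_0(X_0,Y)\le Ce^{-\mu_0D(X_0,Y)},\qquad |\de(Y)|\le CD(X_0,Y)
\end{equation}
for $Y\in\M$ preceding $X_0$ by at least $1$. Note that $\{Y\,|\,D(X_0,Y)\le r\}$ has volume at most $Kr^3$.

\begin{lem}\label{lem-persist}
For $(x_0,\la_0)\in\R^2\times J$ and $\tau\ge1$, there is $(y,\la)\in\R^2\times J$ with $|y-x_0|\le K_1\tau+C$ and
\[
T_U(y,\la)\le T_U(x_0,\la_0)-\tau,\qquad H(y,\la)\ge H(x_0,\la_0)-\ga/4 .
\]
The same holds with $T_V$ and $-H$ in place of $T_U$ and $H$.
\end{lem}
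\begin{proof}
Take $s=H(x_0,\la_0)-\ga/4$, so that $w(X_0)\ge c$. Let $K_1=L/\mu_0$. By \eqref{tail}, the region $|y-x_0|>K_1\tau+C$ contributes less than $c$ to \eqref{duhamel} if $C$ is large. So $w(Y)>0$ at some other point $Y=(t,y)$ of the domain of integration. Take $\la=\la(Y)$. For the last statement, exchange $U$ and $V$.
\end{proof}

With $V=U$, this lemma and \eqref{slope} show that the slope of a wave measure is nonzero. Thus $p=e/c$ defines its direction and speed.

Call the points $z\in\Z^2$ \emph{sites}, and let $h^+(z)$ and $h^-(z)$ be the maximum and the minimum of $H$ on $(z+[-\frac12,\frac12]^2)\times J$. Fix a site and a sign. Let $s=h^\pm(z)$ be attained at $(x_0,\la_0)$, and let $X_0=(T_U(x_0,\la_0),x_0)$. Then $w(X_0)=0$. With a delay $\tau_0\ge2$ chosen below, define a measure on $\M\cap\{t\le t_0-\tau_0\}$ by
\[
d\nu=G_k(X_0,Y)\,(g+k)\,(w/\de)\,dY .
\]
Formula \eqref{duhamel} becomes the mean value property
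\begin{equation}\label{mean}
\int\de\,d\nu=0 .
\end{equation}
Define the set of \emph{allowed} points and the \emph{rejected mass} by
\[
\mathcal A=\{\pm\de\ge-\ga/2\},\qquad \ka^\pm(z)=\nu\{\pm\de<-\ga/2\}.
\]
If $Y=(t,y)$ is allowed, then
\begin{equation}\label{allowed}
T_U(y,\la(Y))\le t+1\ \text{ for the sign }+,\qquad T_V(y,\la(Y))-s\le t+1\ \text{ for the sign }- .
\end{equation}
Let $z'$ be a site nearest to $y$. By \eqref{allowed}, we can fix $\tau_0=C$ so that $T_U(z')\le T_U(z)-1$ for the sign $+$, and $T_V(z')\le T_V(z)-1$ for the sign $-$.

Lower bounds for $\nu$ will use small pieces of the two fronts. The \emph{$U$-patch} at $(y,\la)\in\R^2\times J$ is the set of points $(T_U(y',\la'),y')$ with $\la'\in J$ and $|y'-y|+|\la'-\la|\le c$. The \emph{$V$-patch} is defined with $T_V-s$ in place of $T_U$. Patches lie in $\F$ and have measure bounded below. We take $c$ so small that they have diameter at most $1$ and $|H(y',\la')-H(y,\la)|\le\ga/8$.

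Lemma \ref{lem-persist} with $\tau=\tau_0+1$ gives a patch within distance $C$ of $X_0$ on which $\nu$ has density at least $c$. So $\nu$ has total mass at least $c$. By \eqref{mean}, \eqref{tail} and the Cauchy--Schwarz inequality,
\begin{equation}\label{mass}
\frac\ga2\ka^\pm(z)\le\int_{\mathcal A}\pm\de\,d\nu\le C\nu(\mathcal A)^{1/2},\qquad\text{and hence}\qquad c\le\nu(\mathcal A)\le C .
\end{equation}

The next lemma bounds the rejected mass from below by the kernel $\bar G$, which does not depend on the site or the sign.

\begin{lem}\label{lem-reject}
Let $z$, $s=h^\pm(z)$ and $X_0$ be as above. Let $(y,\la)\in\R^2\times J$ satisfy $\pm(H(y,\la)-s)\le-\ga$. Put $t_*=T_V(y,\la)-s$ for the sign $+$, and $t_*=T_U(y,\la)$ for the sign $-$. If $S\ge0$ and $t_*-S\le t\le t_0-1$, then
\begin{equation}\label{reject}
\ka^\pm(z)\ge ce^{-K(S+\ep|y-x_0|)}\,\bar G(X_0,(t,y)).
\end{equation}
In particular,
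\begin{equation}\label{reject-near}
\ka^\pm(z)\ge ce^{-K_2|y-x_0|}.
\end{equation}
\end{lem}
\begin{proof}
We treat the sign $+$. For the other sign, use a $U$-patch in the same way. Increasing $S$, we may assume that $S\ge\ep|y-x_0|+C$ with $C$ large. It then suffices to prove $\ka^+(z)\ge ce^{-KS}\bar G(X_0,Y)$, where $Y=(t,y)$.

Apply the second statement of Lemma \ref{lem-persist} at $(y,\la)$ with $\tau=5S$. Let $Y'=(t',y')$ be any point of the $V$-patch at the resulting point. Then
\[
|y'-y|\le KS,\qquad t'\le t-3S,\qquad t_0-t'\le KS/\ep .
\]
Moreover, $V^s(Y')>U(Y')$, so $\la(Y')=V^s(Y')$ and $\de(Y')<-\ga/2$. For $\ell\in I=[t-t'-2S,\,t-t'-S]$, Lemma \ref{lem-kernel} gives
\[
G_k(X_0,Y')\ge e^{-KS}G_k(X_0,Y-\ell)\ge ce^{-KS}G_k(X_0-\ell,Y-\ell),
\]
because $\ep\ell\le KS$. Since $\ell\ge S\ge\tau_0$, \eqref{k-bounds} and the monotonicity of $\bar k$ show that
\[
\frac1S\int_Ik(r-\ell,x)\,d\ell\le\bar k(r,x)+\ep+\frac CS\le\bar k(r,x)+2\ep,\quad r\le t_0 .
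\]
Average over $\ell\in I$ and use Jensen's inequality in the Feynman--Kac formula. We obtain
\[
G_k(X_0,Y')\ge ce^{-KS-2\ep(t_0-t)}\bar G(X_0,Y)\ge ce^{-KS}\bar G(X_0,Y).
\]
On the patch, $(g+k)w/\de\ge c/S$ by \eqref{ratio}. Integration over the patch proves \eqref{reject}. For \eqref{reject-near}, take $t=t_0-1-|y-x_0|$ and $S=(L+1)|y-x_0|+C$, and use $\bar G\ge e^{-L(t_0-t)}G_0$.
\end{proof}

\subsection{The Crossing Estimate}

We join $z$ to $z'$ by a curve that follows a likely trajectory of $\bar G$. Let $Y=(t,y)$ be allowed, $D=D(X_0,Y)$ and $n=\lfloor t_0-t\rfloor-1\ge1$. There are points $Z_j=(t_0-j,\xi_j)$, $1\le j\le n$, such that, with $\xi_0=x_0$ and $\xi_{n+1}=y$, consecutive points $\xi_j$ are within distance $K\sqrt D$, all of them are within distance $KD$ of $x_0$, and
\begin{equation}\label{vertex}
\bar G(X_0,Y)\le KD^3\,\bar G(X_0,Z_j)\,\bar G(Z_j,Y),\quad1\le j\le n .
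\end{equation}

Indeed, sample these points from the bridge associated with $\bar G$. Its density with respect to the Brownian bridge is at most $e^{LD}$. By Gaussian tails, the distance bounds fail with probability at most $\frac12$ if $K$ is large. The point $\xi_j$ has density $\bar G(X_0,Z_j)\bar G(Z_j,Y)/\bar G(X_0,Y)$. There are at most $D$ points, and the distance bounds confine them to an area of order $D^2$. So, with a larger $K$, \eqref{vertex} excludes further probability at most $\frac14$.

Choose such points measurably in $Y$. The polygon through $z,\xi_0,\dots,\xi_{n+1},z'$ is called the \emph{arc} of $Y$.

\begin{lem}\label{lem-cross}
If $\ep$ is small, depending only on $L$, the following holds. Let $z^+,z^-$ be sites with $h^+(z^+)-h^-(z^-)\ge2\ga$. Let $X^\pm$ be their points $X_0$, let $\ka^\pm=\ka^\pm(z^\pm)$, and let $Y^\pm$ be allowed points whose arcs meet. Then, with $D=\max_\pm D(X^\pm,Y^\pm)$,
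\[
\Gamma:=\bar G(X^+,Y^+)\,\bar G(X^-,Y^-)\le C(\ka^++\ka^-)e^{-3\ep D}.
\]
\end{lem}
\begin{proof}
Let $x^\pm$ and $y^\pm$ be the space components of $X^\pm$ and $Y^\pm$. All points involved are within distance $KD$ in space and $KD+C$ in time. Let $\{i,j\}=\{+,-\}$. Because $Y^j$ is allowed, $(y^j,\la(Y^j))$ satisfies the hypothesis of Lemma \ref{lem-reject} for the other site $z^i$. By \eqref{allowed} and $h^+(z^+)\ge h^-(z^-)$, the corresponding $t_*$ exceeds the time of $Y^j$ by at most $1$.

\smallskip
\noindent\textbf{Step 1.} We switch the paths. Since the arcs meet, they have vertices $Z^\pm=(r^\pm,\xi^\pm)$ as in \eqref{vertex} with $|\xi^+-\xi^-|\le K\sqrt D$. Choose the labels so that $r^i\ge r^j$. Let $\ell=r^i-r^j+1$ and $S=\sqrt D+3$. By Lemma \ref{lem-kernel}(ii) and \eqref{shift},
\[
\bar G(X^i,Z^i-\ell)\ge ce^{-K\ep D}\bar G(X^i,Z^i),\qquad \bar G(Z^j-S,Y^j-S)\ge\bar G(Z^j,Y^j).
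\]
Also $D(Z^i-\ell,Z^j-S)\le K\sqrt D$. Apply Lemma \ref{lem-kernel}(i), and then \eqref{reject} at the point $Y^j-S$. This gives
\[
\ka^i\ge ce^{-K(\ep D+\sqrt D)}\,\bar G(X^i,Z^i)\,\bar G(Z^j,Y^j).
\]
By \eqref{vertex} and $\bar G\le G_0$, it follows that
\begin{align*}
\Gamma&\le Ce^{K\ep D}\ka^i\,\bar G(X^j,Z^j)\,\bar G(Z^i,Y^i)\\
&\le C\ka^i\exp\Big(K\ep D-\frac{|x^j-\xi^j|^2+|\xi^i-y^i|^2}{4D}\Big)
\le C\ka^i\exp\Big(K_3\ep D-\frac{|x^j-y^i|^2}{12D}\Big).
\end{align*}

\noindent\textbf{Step 2.} Let $\de_0=\mu_0/(2K_2)$. If $|x^j-y^i|\ge\de_0D$, then Step 1 gives
\[
\Gamma\le C\ka^ie^{(K_3\ep-\de_0^2/12)D}.
\]
Otherwise \eqref{reject-near} gives $\ka^j\ge ce^{-\mu_0D/2}$, and \eqref{tail} gives
\[
\Gamma\le Ce^{-\mu_0D}\le C\ka^je^{-\mu_0D/2}.
\]
It remains to choose $\ep$ with $(K_3+3)\ep\le\de_0^2/12$ and $3\ep\le\mu_0/2$.
\end{proof}

We now define the walks. Fix a \emph{level} $\si\in\R$. The \emph{height} of a site for the sign $\pm$ is $a^\pm(z)=\pm(h^\pm(z)-\si)$. The site is \emph{active} for this sign if $a^\pm(z)\ge\ga$. At each active site, choose $Y$ with law proportional to
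\[
(a^\pm(z)\pm\de)\,\mathbf 1_{\mathcal A}\,\nu ,
\]
which is a Doob transform of $\nu$, and draw its arc from $z$ to $z'$. The choices for different sites, signs and levels are independent. We write $\bP$ and $\bE$ for this auxiliary randomness, and omit the sign when it is clear.

\begin{prop}\label{prop-walk}
The random arcs have the following properties, with $\fe(z)=0$.
\begin{itemize}
\item[\rm(i)] From $z$ to $z'$, $T_U$ (for the sign $+$) or $T_V$ (for the sign $-$) decreases by at least $1$. The diameter of the arc exceeds $r$ with probability at most $Ce^{-cr}$.
\item[\rm(ii)] We have $a(z')\ge\ga/2$ and
\[
\bE\frac1{a(z')}\le\frac1{a(z)}-\frac{c\ka(z)-\fe(z)}{a(z)^2}.
\]
\item[\rm(iii)] The positive arc from $z^+$ and the negative arc from $z^-$ meet with probability at most
\[
C\Big(\frac{\ka^+(z^+)}{a^+(z^+)^2}+\frac{\ka^-(z^-)}{a^-(z^-)^2}\Big)e^{-c|z^+-z^-|}.
\]
\end{itemize}
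\end{prop}
\begin{proof}
By \eqref{ratio}, \eqref{mass} and $|w|\le1$, the density of $Y$ is at most $CG_k(X_0,Y)$. So (i) follows from \eqref{tail} and the choice of $\tau_0$.

We have $a(z')\ge a(z)\pm\de(Y)\ge\ga/2$. Therefore
\[
\bE\frac1{a(z')}\le\Big(a(z)+\frac1{\nu(\mathcal A)}\int_{\mathcal A}\pm\de\,d\nu\Big)^{-1}\le\frac1{a(z)+c\ka(z)} .
\]
Since $\ka(z)\le Ca(z)$, this gives (ii).

By \eqref{k-bounds}, the density of $Y$ is also at most $Ce^{\ep D(X_0,Y)}\bar G(X_0,Y)$. So, where the arcs meet, Lemma \ref{lem-cross} bounds the joint density of $(Y^+,Y^-)$ by $C(\ka^++\ka^-)e^{-\ep D}$. There we have $D\ge|z^+-z^-|/K$. Integrate, and use $a^+(z^+)+a^-(z^-)\le C(1+|z^+-z^-|)$ to obtain (iii).
\end{proof}

\subsection{The Half-Plane Solution}\label{sub-half}

Let $\rho(x)=x\cdot e_1$ and $\HH=\{\rho\ge0\}$, and let $v=v^E$ with $E=\{\rho\le0\}$. We also need the walks when $U$ is a wave and $V=v$. We call this the \emph{half-plane case}, and the previous one the \emph{wave case}. In the half-plane case we take $\ga=1$, and an active site must in addition satisfy $\rho(z)\ge\rho_0$, where $\rho_0$ is a large parameter.

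\begin{lem}\label{lem-half}
In the half-plane case, the arcs can be defined so that Proposition \ref{prop-walk} holds with $\fe(z)=Ce^{-c\sqrt{\rho(z)}}$, and the arc from $z$ has diameter at most $\rho(z)/2$. The constants do not depend on $\rho_0$.
\end{lem}
\begin{proof}
Write $\rho=\rho(x_0)$. Since $T_v(x_0)\ge c\rho$, the functions $w$, $g$ and $k$ are defined for $t\ge t_0-\rho^{3/4}$, and \eqref{k-bounds} holds there by Lemma \ref{lem-width}. The estimates \eqref{steep}, \eqref{ratio} and \eqref{tail} hold for $|y-x_0|\le\rho/2$. Apply Duhamel's formula from time $t_0-\rho^{3/4}$. By Lemma \ref{lem-width}(iii), \eqref{tail} and Gaussian tails, \eqref{duhamel} holds with the integral restricted to $D(X_0,Y)\le\rho^{3/4}$ and with an error at most $C\exp(L\tau-c\rho^{3/4})$. Hence Lemma \ref{lem-persist} holds for $\tau\le\rho^{2/3}$ and large $\rho$.

Restrict $\nu$ to $D(X_0,Y)\le\rho^{3/4}$, and define $\ka^\pm(z)$ by the same formula as before. Restrict $\mathcal A$ further to $D(X_0,Y)\le\rho^{1/2}$. By \eqref{tail}, this introduces errors at most $Ce^{-c\sqrt\rho}$ in \eqref{mean} and \eqref{mass}. Properties (i) and (ii) follow as before, and arcs have diameter at most $K\sqrt\rho$.

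Lemma \ref{lem-reject} holds when $S+|y-x_0|\le\rho^{3/5}$. Indeed, its proof then uses Lemma \ref{lem-persist} with $\tau\le C\rho^{3/5}$, and points $Y'$ with $D(X_0,Y')\le C\rho^{3/5}$. If two arcs meet, then $\rho(z^+)$ and $\rho(z^-)$ are comparable, and the proof of Lemma \ref{lem-cross} uses Lemma \ref{lem-reject} only with $S+|y-x_0|\le C\sqrt\rho$. So (iii) holds as well.
\end{proof}

\section{Oscillation Estimates and a Liouville Theorem}\label{sec-count}

Fix $p=|p|e_1\ne0$; constants may now depend on $p$. We treat the two cases together. Let $\mathbb L\subset\R$ be a $1$-separated set of levels. Let $a_\infty\in[2\ga,\infty]$ be an upper bound for all heights at these levels, and put
\[
\chi(a)=1/a-1/a_\infty\ge0 .
\]
Let $\al>0$ be small. In the half-plane case we take $a_\infty=\infty$ and $\al=\rho_0^{-3}$.

A \emph{path} of a given sign and level starts at an active site $z_0$ and follows the arcs through sites $z_1,z_2,\dots$, stopping if it reaches an inactive site. It never revisits a site, so it is a Markov chain. Two paths of the same sign and level coincide after a common site. Write $a_m=a(z_m)$, and let $d_m$ be the diameter of the arc from $z_m$. A path is \emph{$r$-regular} if, for all $m$,
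\[
a_m\ge\ga,\qquad d_0+\dots+d_m\le C_1m+r,\qquad |p|d_m\le m/4+r .
\]

\begin{lem}\label{lem-path}
There are $C_1$, independent of $\al$, and $r_\al$ with the following property. If $\chi(a_0)\le\al$ and $r\ge r_\al$, the path is $r$-regular with probability at least $1-5\al$. Moreover, summing over its active sites,
\begin{equation}\label{summable}
\bE\sum_m\frac{\ka(z_m)}{a_m^2}\le C\al,\qquad \bP\Big(\sup_m\chi(a_m)\ge\vartheta\Big)\le\frac{2\al}\vartheta\quad(\vartheta>0).
\end{equation}
\end{lem}
\begin{proof}
We first check that $\sum_m\fe(z_m)/a_m^2\le\al$ in the half-plane case. Let $n_m=T_U(z_m)+\si$ for a positive path, and $n_m=T_v(z_m)$ for a negative one. These numbers are $1$-separated. In the first case $n_m=T_v(z_m)-a_m+O(1)$. So in both cases $1+|n_m|\le C\rho(z_m)a_m$, and
\[
\sum_m\frac{\fe(z_m)}{a_m^2}\le\sum_m\frac{C\rho_0^{-4}}{(1+|n_m|)^2}\le\rho_0^{-3}.
\]
By Proposition \ref{prop-walk}(ii), the process
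\[
\chi(a_m)+\al+\sum_{i<m}\frac{c\ka(z_i)-\fe(z_i)}{a_i^2},
\]
stopped with the path, is a nonnegative supermartingale with initial value at most $2\al$. This gives \eqref{summable}. If $a_m<\ga$, then $\chi(a_m)\ge\frac12$, so this happens with probability at most $4\al$. The $d_m$ have uniform conditional exponential moments. By Markov's inequality and summation over $m$, the other two conditions fail with probability at most $Ce^{-cr}$ for a suitable $C_1$.
\end{proof}

Let $\iota_0=1/(4C_1)$. A pair $(x,r)$ with $r\ge r_\al$ is a \emph{seed} if
\[
|T_W(y)-T_W(x)-p\cdot(y-x)|\le\iota_0(|y-x|+r),\quad W=U,V,
\]
for all $y\in\R^2$ (all $y\in\HH$ in the half-plane case). The seed \emph{carries} the level $\si\in\mathbb L$ if, for each sign, $B_r(x)$ contains an active site with $\chi(a)\le\al$. A path from the seed consists of the segment from $x$ to such a site, followed by the path from that site. We call it regular if it is $r$-regular.

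Let $y$ lie on the $m$-th arc of a regular path from $(x,r)$. Proposition \ref{prop-walk}(i) and the definition of a seed give
\[
|y-x|\le C_1m+2r,\qquad p\cdot(y-x)\le-m/2+Cr .
\]
Hence, for some $C_2\ge1$,
\begin{equation}\label{cone}
m+|y-x|\le C_2\big(r+(\rho(x)-\rho(y))^+\big).
\end{equation}
So along a regular path $\rho\to-\infty$ in the wave case. In the half-plane case the path ends in $\{\rho<\rho_0\}$.

Consider finitely many seeds with centers on the vertical line $\{\rho=b\}$, \emph{separated} in the sense that
\[
|x-x'|\ge3C_2(r+r').
\]
Choose $N$ distinct pairs, each consisting of a seed and a level that it carries. Let $N_0$ be the number of distinct levels used. For each level, order its seeds along the line and start one path from each, with alternating signs.

Let $\Lambda$ be a vertical line strictly to the left of all centers and starting sites. In the half-plane case we take $\Lambda=\{\rho=2\rho_0\}$. The \emph{tail} of a regular path is its part from the last visit to $\{\rho=b\}$ until the next visit to $\Lambda$. Its endpoint $y\in\Lambda$ is the \emph{hit}. Given $d\ge1$, the hit of a path of sign $\pm$ and level $\si$ is \emph{clean} if $\pm(h-\si)>0$ on the segment $y+[-d,d]e_2$. Let $N_1$ be the number of regular paths whose hit is not clean, and set
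\[
\om_d(y)=\osc_{y+[-d,d]e_2}h .
\]
The following estimate replaces the monotonicity of the zero number.

\begin{lem}\label{lem-count}
Let $\Lambda'\subset\Lambda$ be an interval containing all hits permitted by \eqref{cone}. If $\al$ is small, then
\[
\frac34N-2\,\bE N_1-N_0\le\frac1{2d}\int_{\Lambda'}(1+\om_d).
\]
\end{lem}
\begin{proof}
\textbf{Step 1.} Fix a level. Call a site \emph{crossed} if a positive path uses its arc and this arc meets an arc used by a negative path. The event that a site is visited by a path of a given sign is independent of its own arc and of all arcs of the other sign. By Proposition \ref{prop-walk}(iii), the expected number of crossed sites is thus at most
\[
C\sum_\pm\sum_{z\text{ active}}\bP(z\text{ is visited by a path of sign }\pm)\,\frac{\ka^\pm(z)}{a^\pm(z)^2}.
\]
By \eqref{summable}, the sum of this over all levels is at most $C\al N$.

\smallskip
\noindent\textbf{Step 2.} We delete paths, level by level. After each deletion we delete at most one more path so that the signs still alternate. First delete the irregular paths. By \eqref{cone} and separation, each remaining path avoids the discs $B_{r'}(x')$ of the other seeds. These paths also meet $\{\rho=b\}$ within disjoint intervals about their centers. So the tails start in the same order as the seeds.

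To each positive tail that meets a negative tail, assign the initial site $z$ of the first arc on which this happens. This site is crossed. We claim that the assignment is injective. If two tails give the same $z$, their paths coincide from $z$ on. The common part misses $\{\rho=b\}$, so $z$ lies on both tails. The parts of the two tails up to $z$ form a curve in the strip between $\Lambda$ and $\{\rho=b\}$. This curve joins their starting points and meets no negative tail. But some negative tail starts between these points and crosses the strip, which is impossible.

Delete these positive tails, and then the paths whose hit is not clean. By Step 1 and Lemma \ref{lem-path}, the expected total number of remaining paths is at least $(1-C\al)N-2\bE N_1$.

\smallskip
\noindent\textbf{Step 3.} Suppose that $n_\si$ paths remain at level $\si$. Consecutive tails are disjoint and cross the strip, so their hits are in the same order as their seeds. Between consecutive hits there is a zero of $h-\si$ at distance more than $d$ from both. Hence the set of $y\in\Lambda'$ such that $h$ takes the value $\si$ on $y+[-d,d]e_2$ has length at least $2d(n_\si-1)$. Each $y$ has this property for at most $1+\om_d(y)$ levels. Sum over the levels and take expectations.
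\end{proof}

In the next proposition, $\PP$ and $\EE$ refer to the law of a random triple. Only vertical stationarity is required.

\begin{prop}\label{prop-liouville}
Let $(f,U,V)$ be a random triple with $(f,U),(f,V)\in\X$, whose law is invariant under $(f,U,V)\mapsto(f\cdot y,\Pi_yU,\Pi_yV)$ for $y\in\R e_2$. Suppose that $T_U$ and $T_V$ are almost surely $p\cdot x+o(|x|)$, and that
\[
\sup_{x\in\R^2}\EE\,\om_d(x)=o(d)\quad\text{as }d\to\infty .
\]
Then $U=V$ almost surely.
\end{prop}
\begin{proof}
Let $\Theta\in[0,\infty]$ be the oscillation of $H$ on $\R^2\times J$. If $\Theta=0$, then $H\equiv0$, so $U=V$ on $\M$, and $U\equiv V$ by \eqref{duhamel}. Suppose then that $\PP(\Theta\ge4\ga)>0$ for some $\ga\in(0,1]$. Fix $\al$ as in Lemma \ref{lem-count}. On the event $\{\Theta\ge4\ga\}$ we distinguish two cases.

\textbf{Case 1.} If $\Theta=\infty$, take $\mathbb L=\Z$, $a_\infty=\infty$ and $\Theta'=2/\al+2$.

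\textbf{Case 2.} If $\Theta<\infty$, let $\mathbb L$ consist of the midpoint of the range of $H$. Take $a_\infty=\Theta/2$ and $\Theta'=\Theta-\al\ga^2$.

Call $x$ \emph{good} if $\Theta\ge4\ga$, $(x,r)$ is a seed, and the oscillation of $H$ on $B_{r-1}(x)\times J$ is at least $\Theta'$. In both cases the seed then carries a level. Fix $r$ so large that $q=\PP(0\text{ is good})>0$. Choose a maximal $6C_2r$-separated set of good points in $[0,R]e_2$, with one level for each. Their number $N$ is at least $1/(12C_2r)$ times the length of the set of good points, and this length has expectation $qR$.

We use the lines $\Lambda_j=\{\rho=-r-j\}$, $1\le j\le n$, where $n\ge r$. By \eqref{cone}, the hits of a regular path lie on its first $Cn$ arcs. An arc of diameter $d_m$ meets at most $d_m+1$ of the lines. So the arcs with $d_m>d$ contain at most $Cne^{-cd}$ hits in expectation.

If an arc with $d_m\le d$ contains a hit that is not clean, then $\pm(h-\si)\le0$ at some point within distance $2d$ of $z_m$. Then $a_m\le Cd$, and $\ka(z_m)\ge ce^{-2K_2d}$ by \eqref{reject-near}. By \eqref{summable}, the expected number of such hits is at most a constant $C(d)$. Thus the average of $\bE N_1$ over $j$ is at most
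\[
N\big(Ce^{-cd}+C(d)/n\big).
\]
For every large $d$, we can choose $n$ so that this is at most $N/8$. Lemma \ref{lem-count} then gives
\[
\frac N2\le N_0+\frac1n\sum_{j=1}^n\frac1{2d}\int_{\Lambda_j'}(1+\om_d),
\]
where the $\Lambda_j'$ are deterministic intervals of length $R+O(1)$. The number $N_0$ is at most $C+\osc_{B_{R+r}(0)}h$, whose expectation is $o(R)$ by dominated convergence. Take expectations, divide by $R$, and let $R\to\infty$. We find
\[
\frac q{24C_2r}\le\frac{1+\sup_x\EE\,\om_d(x)}{2d}.
\]
This is false for large $d$.
\end{proof}

\section{Stability of Random Traveling Waves}\label{sec-stability}

The law of $(f,U^f)$ is a wave measure. So Theorem \ref{thm-stability}(i) is a special case of the following statement.

\begin{thm}\label{thm-measure}
Let $\fm$ be a wave measure with direction $e$, and let $u$ be front-like in direction $e$. Then $\|\Pi_xu-\Pi_xU\|_Q\to0$ in $\fm$-probability as $x\cdot e\to\infty$, for every $Q$.
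\end{thm}

Rotate the coordinates so that the slope is $p=|p|e_1$. Let $v$ be the half-plane solution and $h=T_v-T_U$. The increments of $h$ are vertically stationary under $\fm$. For $\iota>0$ and $x\in\HH$, let $r_\iota(x)$ be the supremum of those $r\in\{1,2,4,\dots\}$ for which
\[
\osc_{B_r(x)\cap\HH}h\ge\iota r,
\]
with $\sup\emptyset=0$. The next proposition shows that $v$ does not develop other slopes at intermediate scales.

\begin{prop}\label{prop-flat}
For every $\iota>0$, we have $\displaystyle\lim_{M\to\infty}\limsup_{b\to\infty}\fm\big(r_\iota(be_1)\ge M\big)=0$.
\end{prop}

We first deduce the theorem from it.

\begin{proof}[Proof of Theorem \ref{thm-measure}]
By vertical stationarity it suffices to consider $x_n=b_ne_1$ with $b_n\to\infty$. By Lemma \ref{lem-data}, along a subsequence $(f\cdot x_n,\Pi_{x_n}U,\Pi_{x_n}u)$ converges in law to a vertically stationary triple $(f,U,W)$, together with the arrival times. Here $(f,U)$ has law $\fm$ and $(f,W)\in\X$. Let $h_\infty=T_W-T_U$. Since $|T_u-T_v|\le C$, for each $x\in\R^2$ the event
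\[
\Big\{\osc_{B_r(x)}h_\infty>\iota r+2C\ \text{ for some dyadic }r\ge M\Big\}
\]
has probability at most $\limsup_{b\to\infty}\fm(r_\iota(be_1)\ge M)$. This bound does not depend on $x$. The function $h_\infty$ is $2L$-Lipschitz and $\iota$ is arbitrary. So Proposition \ref{prop-flat} gives $h_\infty(x)=o(|x|)$ almost surely, and $\sup_x\EE\osc_{B_d(x)}h_\infty=o(d)$. By Proposition \ref{prop-liouville}, $W=U$ almost surely. This holds for every subsequential limit, which proves the theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-flat}]
We use the half-plane case of Section \ref{sec-count} with $\mathbb L=\Z$.

\smallskip
\noindent\textbf{Step 1.} We show that \eqref{slope} implies $h(x)=o(|x|)$ on $\HH$. Fix a large $\rho_0$. On the strip $\{0\le\rho\le\rho_0\}$ the claim holds because $T_v$ is bounded there. Suppose that $|h(z)|\ge\de|z|$ for some $\de>0$ and arbitrarily distant sites $z\in\HH$. Start a path at such a site, with the sign of $h(z)$ and the level $\lfloor h(z)/2\rfloor$. With positive probability it is $r_\al$-regular, and then $|z_m-z|\le C_1m+r_\al$.

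Both $T_U(y)$ and $T_v(y)$ are at least $-o(|y|)$ on $\HH$, and one of them decreases by at least $1$ at every step. So the path stops after $O(|z|)$ steps. It stops at a site $y$ of the strip with $|y|=O(|z|)$ and positive height. Then $|h(y)|\ge\de|z|/2-C$, a contradiction. In particular, $r_\iota(x)$ is almost surely finite.

\smallskip
\noindent\textbf{Step 2.} We construct seeds. We may assume $3\iota\le\iota_0$. Let $\rho_0$ be large and $b\ge3\rho_0$. Let $M$ be large in terms of $\rho_0$ and $\iota$, and let $M^*>M$. Let $\mathcal B$ be the set of $x$ with $\rho(x)=b$ such that $M\le r_\iota(x)\le M^*$ and
\begin{equation}\label{U-good}
|T_U(y)-T_U(x)-p\cdot(y-x)|\le\iota(|y-x|+M)\quad\text{for all }y .
\end{equation}
For $x\in\mathcal B$, the maximality of $r_\iota(x)$ gives
\[
|h(y)-h(x)|\le2\iota(|y-x|+r_\iota(x)),\quad y\in\HH .
\]
So $(x,2r_\iota(x))$ is a seed. Take two points of $B_{r_\iota(x)}(x)\cap\HH$ at which the values of $h$ differ by at least $\iota r_\iota(x)-1$. Moving them to nearby sites in $\{\rho\ge3\rho_0\}$ changes $h$ by at most $C\rho_0$. Hence, using these two sites, the seed carries at least $\iota r_\iota(x)/2$ levels.

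Let $\mathcal B_R=\mathcal B\cap(be_1+[0,R]e_2)$. By the Vitali covering lemma, there is a separated family of such seeds with centers in $\mathcal B_R$ and $\sum r_\iota(x)\ge c|\mathcal B_R|$. Using all the levels just found, we get $N\ge c\iota|\mathcal B_R|$.

\smallskip
\noindent\textbf{Step 3.} We count on $\Lambda=\{\rho=2\rho_0\}$ with $d=\rho_0^{3/2}$. By Lemma \ref{lem-half}, an arc that meets $\Lambda$ has diameter at most $2\rho_0$. So a hit is clean if all heights along the path are at least $\rho_0^2$. By \eqref{summable}, this fails with probability at most $2\al\rho_0^2=2/\rho_0$. Lemma \ref{lem-count} therefore gives
\[
c\iota|\mathcal B_R|\le N_0+\frac1{2d}\int_{\Lambda'}(1+\om_d),\qquad|\Lambda'|=R+O(1).
\]
The number $N_0$ is at most $C$ plus the oscillation of $h$ on $B_{R+O(1)}(0)\cap\HH$. By Step 1, this has expectation $o(R)$. On $\Lambda$ we have $0\le T_v\le C\rho_0$. Take expectations, divide by $R$, and let $R\to\infty$. We obtain
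\[
c\iota\,\fm(be_1\in\mathcal B)\le\frac1d\Big(C\rho_0+\int\osc_{[-d,d]e_2}T_U\,d\fm\Big).
\]
The right side does not depend on $b$, $M$ or $M^*$. It tends to $0$ as $\rho_0\to\infty$, by \eqref{slope} and $p\cdot e_2=0$. The probability that \eqref{U-good} fails at $be_1$ is independent of $b$ and tends to $0$ as $M\to\infty$. Let $M^*$, $b$, $M$ and $\rho_0$ tend to infinity, in this order.
\end{proof}

\section{Uniqueness and Recurrence of Random Traveling Waves}\label{sec-unique}

\begin{proof}[Proof of Theorem \ref{thm-uniqueness}]
Let $\fm$ be a wave measure with direction $e$. Let $u_b$ solve \eqref{main} with initial data $\mathbf 1_{\{x\cdot e<-b\}}$. By Theorem \ref{thm-measure} and the invariance of $\fm$,
\[
\Pi_0u_b\to U\quad\text{locally uniformly, in $\fm$-probability, as }b\to\infty .
\]
The left side is a measurable function of $f$ alone. So it converges in $\PP$-probability to a limit $\Phi_e(f)$ that does not depend on $\fm$, and $\fm$ is the law of $(f,\Phi_e(f))$. Hence there is at most one wave measure with direction $e$. In particular, every random traveling wave with direction $e$ equals $\Phi_e$ almost surely.
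\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-recurrence}]
With $\fm$ and $\Phi_e$ as above, let $\X_0$ be the set of $(f,U)\in\X$ such that $\Pi_yU=\Phi_e(f\cdot y)$ for almost every $y$. This set is Borel and invariant, and it has full measure by Fubini's theorem. Two of its elements with the same $f$ coincide, since $y\mapsto\Pi_yU$ is continuous. So $\X_0$ is the graph of a random traveling wave, whose law is $\fm$.

The profile $\Pi_xU^f(t,y)$ and the gradient
\[
\nabla T_{U^f}(x)=-\frac{\nabla U^{f\cdot x}(0,0)}{U^{f\cdot x}_t(0,0)}
\]
are bounded measurable functions of $f\cdot x$. In the almost periodic case, $\Om$ is a compact abelian group and $\PP$ is its Haar measure. Such functions are then $L^2(\PP)$ limits of finite linear combinations of characters. Along an orbit, these are trigonometric polynomials with frequencies in the frequency module. By the ergodic theorem, the convergence holds in the Besicovitch seminorm along almost every orbit.
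\end{proof}

\section{Existence of Random Traveling Waves}\label{sec-existence}

We recall the construction of the spreading shape from \cite{LiZl19}. Let $\tau(y,x)=T_{v^{\{y\}}}(x)$. By Lemma \ref{lem-width}, a wave or a solution $v^E$ lies above $\varphi(\cdot-y)$ a bounded time after its arrival at $y$. So, by comparison,
\begin{equation}\label{subadd}
\tau(x,z)\le\tau(x,y)+\tau(y,z)+C,\qquad T_U(x)\le\tau(0,x)+C\quad\text{for }(f,U)\in\X .
\end{equation}
Also $c|x-y|-C\le\tau(y,x)\le C_0(1+|x-y|)$. The subadditive ergodic theorem gives a deterministic, convex, positively homogeneous function $\mathcal N$, positive away from $0$, such that
\begin{equation}\label{shape}
\tau(0,x)=\mathcal N(x)+o(|x|)\quad\text{almost surely}.
\end{equation}
The spreading shape is $\mathcal S=\{\mathcal N\le1\}$. By \eqref{subadd}, the slope of every wave measure belongs to the polar body
\[
\mathcal S^\circ=\{q\in\R^2\,|\,q\cdot x\le\mathcal N(x)\text{ for all }x\}.
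\]

\begin{lem}\label{lem-extreme}
Let $\fm$ be an invariant probability measure on $\X$ with first marginal $\PP$. Suppose that $p=\int\nabla T_U(0)\,d\fm$ is an extreme point of $\mathcal S^\circ$. Then $\fm$ is the law of a random traveling wave with slope $p$.
\end{lem}
\begin{proof}
Since $\PP$ is ergodic, almost every ergodic component of $\fm$ is a wave measure. Their slopes lie in $\mathcal S^\circ$ and have average $p$, so almost all of them equal $p$. By Theorems \ref{thm-uniqueness} and \ref{thm-recurrence}, these components all equal the law of one random traveling wave.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-existence}]
Let $\xi\in\partial\mathcal S$ be regular, with normal $e$. Then $\mathcal N$ is differentiable at $\xi$. The vector $p=\nabla\mathcal N(\xi)$ is the only maximizer of $q\cdot\xi$ on $\mathcal S^\circ$, so it is an extreme point. Moreover, $p=e/\max_{x\in\mathcal S}x\cdot e$.

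Fix $f$ for which \eqref{shape} holds and for which $f\cdot x$, with $x$ uniform in $B_{rR}(R\xi)$, converges in law to $\PP$ as $R\to\infty$, for every $r>0$. By the ergodic theorem, almost every $f$ has these properties. Let $u$ be spark-like. For $r<|\xi|$, let $\fm_{r,R}$ be the law of $(f\cdot x,\Pi_xu)$ with $x$ uniform in $B_{rR}(R\xi)$.

By Lemma \ref{lem-data}, these laws have limit points $\fm_r$ as $R\to\infty$. Each is an invariant measure on $\X$ with first marginal $\PP$. Along the corresponding sequence, for $y\in\R^2$,
\begin{align*}
y\cdot\int\nabla T_U(0)\,d\fm_r=\int T_U(y)\,d\fm_r
&=\lim\frac1{|B_{rR}|}\int_{B_{rR}(R\xi)}\big(T_u(x+y)-T_u(x)\big)dx\\
&=\frac1{|B_r|}\int_{B_r(\xi)}y\cdot\nabla\mathcal N\,dx .
\end{align*}
In the last step, the integral of the difference involves $T_u$ only on a set of area $O(R)$, where $T_u=\mathcal N+o(R)$. The right side tends to $y\cdot p$ as $r\to0$. By Lemma \ref{lem-extreme}, every limit point of the measures $\fm_r$ as $r\to0$ is the law $\fm^p$ of a random traveling wave with slope $p$.

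If $e$ is a limit of such normals, the corresponding slopes $p_n$ converge to $p=e/\max_{x\in\mathcal S}x\cdot e$. The extreme points of a planar convex body form a closed set. So Lemma \ref{lem-extreme} applies to any limit point of the measures $\fm^{p_n}$. Finally, if $\PP$ is invariant under rotations, then $\mathcal S$ is a disc.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-stability}{\rm(ii)}]
Keep the notation of the previous proof. By Theorem \ref{thm-uniqueness}, $\fm^p$ is the law of $(f,U^f)$. Given $\de>0$, choose a continuous map $\Phi:\Om\to C(Q)$ with $\EE\|U^f-\Phi(f)\|_Q<\de$. By the ergodic theorem, almost surely the average of $\|U^{f\cdot x}-\Phi(f\cdot x)\|_Q$ over $B_{rR}(R\xi)$ has a limit less than $\de$.

The function $(f,W)\mapsto\|W-\Phi(f)\|_Q$ is continuous, and every iterated limit of $\fm_{r,R}$ is $\fm^p$. So the average of $\|\Pi_xu-\Phi(f\cdot x)\|_Q$ has iterated upper limit less than $\de$, for every spark-like $u$. Add the two estimates. The result follows by taking countably many $\de$ and $Q$.
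\end{proof}

\end{document}
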